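\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ind}{\mathop{\downarrow}\nolimits}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SOP}{\mathrm{SOP}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\NTP}{\mathrm{NTP}}
\newcommand{\PM}{\mathrm{PM}^{(2)}}
\newcommand{\NPM}{\mathrm{NPM}^{(2)}}

\title{Properties of independence in $\mathrm{NPM}^{(2)}$ theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
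Mutchnik proved that internally $\NSOP_1$ types are co-$\NSOP_1$ in $\NSOP_3$ theories and in $\mathrm{NDCTP}_2$ theories. We prove this in every theory in which no formula realizes all finite graphs as patterns of consistency, that is, in Bailetti's $\NPM$ theories. We also show that an $\NPM$ theory with symmetric Conant-independence is $\NSOP_1$. Hence a theory with symmetric Conant-independence is simple or has $\TP_2$, which answers a question of Mutchnik. Finally, we show that neither theorem holds when its structural hypothesis is weakened to $\NSOP$, by constructing an $\NTP_2$ theory without the strict order property that is not simple. This refutes a dichotomy conjectured by Bailetti.
\end{abstract}
\maketitle

\section{Introduction}

A recurring aim of classification theory is to find out how much of the theory of independence survives outside the simple theories. For $\NSOP_1$ theories this is well understood, through the work of Chernikov and Ramsey \cite{CR} and of Kaplan and Ramsey \cite{KR} on Kim-independence. In an arbitrary theory, one can ask whether the parts that look tame from the inside also interact tamely with the rest. Chernikov \cite{Che14} showed that simple types are co-simple in $\NTP_2$ theories. Mutchnik \cite{Mu23} showed that internally $\NSOP_1$ types are co-$\NSOP_1$ in $\NSOP_3$ theories and in $\mathrm{NDCTP}_2$ theories. In the same paper he proved two independence theorems for $\NSOP_3$ theories, one of them assuming that Conant-independence is symmetric.

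Chernikov \cite{Che26} has since proved that $\SOP_2=\SOP_3$. Together with Mutchnik's theorem that $\SOP_1=\SOP_2$ \cite{Mu22}, this shows that $\NSOP_3$ theories are $\NSOP_1$. The results of \cite{Mu23} on $\NSOP_3$ theories therefore now follow from \cite{KR}. What remains is to determine how far they extend among theories that do have $\SOP_3$.

The relevant dividing line turns out to be Bailetti's property $\PM$ \cite{Bai24}, which says that some formula realizes every finite graph as its pattern of consistency. Its negation $\NPM$ holds in all $\NSOP_3$, $\NTP_2$, $\mathrm{NDCTP}_2$ and $\mathrm{NATP}$ theories. The paper is organized as follows.

In Section 3 we strengthen the main theorem of \cite{Mu23}.

\begin{theorem}\label{main1}
Let $T$ be any complete theory and $p$ an internally $\NSOP_1$ type. If $\varphi(x,y)$ has $\SOP_1$ with parameters in $p$, then $\varphi(x,y)$ realizes every finite graph with parameters in $p$. In particular, if $T$ is $\NPM$, then every internally $\NSOP_1$ type is co-$\NSOP_1$.
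\end{theorem}

This contains both the $\NSOP_3$ case and the $\mathrm{NDCTP}_2$ case from \cite{Mu23}, and it covers the $\mathrm{NATP}$ theories of \cite{AK}. The formula $\varphi$ need not realize any further pattern (Example \ref{sharp}).

In Section 4 we turn to theories with symmetric Conant-independence. Under $\NSOP_3$, Theorem 1.3 of \cite{Mu23} amalgamates two coheirs with the same Morley sequence. Under the weaker hypothesis $\NPM$, we obtain the full independence theorem.

\begin{theorem}\label{main2}
If Conant-independence is symmetric in $T$, then $T$ is $\NSOP_1$ or has $\PM$. In particular, $T$ is simple or has $\TP_2$.
\end{theorem}

The last assertion answers a question from \cite[Problem 6.3]{GFA}, repeated in \cite[Section 2]{Mu23}. It was known for free amalgamation theories \cite{Con}, and under the additional assumption of the strong witnessing property \cite{GFA}. Bailetti \cite{Bai26} proved the $\PM$ dichotomy for free amalgamation theories satisfying a normality condition.

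Both internal $\NSOP_1$ and symmetry of Conant-independence rule out a strict order. One would like to replace each of them by the absence of the strict order property alone. Both improvements would follow from the dichotomy conjectured in \cite[Question 1.1]{Bai26}, that every $\NSOP$ theory is $\NSOP_3$ or has $\PM$, at least for definable $p$. That conjecture would also imply that every $\NTP_2$ theory without the strict order property is simple, a question going back to Shelah's book \cite{Sh90} (see \cite{Mu26} for its history). In Section 5 we show that all of this fails.

\begin{theorem}\label{main3}
There is a complete theory in a countable language that is $\NTP_2$ and $\NSOP$, and has $\SOP_n$ for every $n\geq 3$. In particular, it is not simple.
\end{theorem}

In this theory the type $x=x$ is internally $\NSOP$ but is not co-$\NSOP_1$. So Theorem \ref{main1} fails for internally $\NSOP$ types, even in $\NTP_2$ theories. Likewise, symmetry cannot be replaced by $\NSOP$ in Theorem \ref{main2}. The familiar $\NSOP$ theories with $\SOP_n$ for all $n$, such as that of the Urysohn sphere \cite{CT}, have $\PM$ \cite{Bai26}.

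Two things are not done here. We do not extend the independence theorem for three types, \cite[Theorem 1.2]{Mu23}. And since our example has every $\SOP_n$, it does not decide whether $\NTP_2\cap\NSOP_n$ is simplicity for a fixed $n\geq4$ \cite[Problem 3.16]{Che14}; see Question \ref{open}.

\section{Preliminaries}

We work in a monster model $\MM$ of a complete theory $T$.

\medskip\noindent\textbf{Classification theory}\medskip

A formula $\varphi(x,y)$ has $\SOP_1$ if there are $(b_\eta)_{\eta\in2^{<\omega}}$ such that the instances $\varphi(x,b_\eta)$ are consistent along each branch, while $\varphi(x,b_{\eta^\frown1})\wedge\varphi(x,b_\nu)$ is inconsistent whenever $\nu\unrhd\eta^\frown0$. It has $\TP_2$ if there are $k$ and $(b_{j,s})_{j,s<\omega}$ such that each row $\{\varphi(x,b_{j,s}):s<\omega\}$ is $k$-inconsistent, while any choice of one instance from each row is consistent. It has the strict order property, $\SOP$, if there are $(b_i)_{i<\omega}$ with $\varphi(\MM,b_i)\subsetneq\varphi(\MM,b_{i+1})$.

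An \emph{infinite chain} for $R(x,y)$ is a sequence $(c_i)_{i<\omega}$ with $R(c_i,c_j)$ for all $i<j$. For $n\geq3$, the formula $R$ has $\SOP_n$ if it has an infinite chain and $R(x_1,x_2)\wedge\dots\wedge R(x_n,x_1)$ is inconsistent. A theory has one of these properties if some formula does.

\begin{fact}\label{collapse}
\emph{(1) (\cite{Mu22,Che26})} A theory has $\SOP_1$ if and only if it has $\SOP_3$.

\emph{(2) (\cite{Sh90}; see \cite{CR})} A theory is simple if and only if it is $\NSOP_1$ and $\NTP_2$.
\end{fact}

\begin{definition}[{\cite[Proposition 6.3]{Bai24}}]
A formula $\varphi(x,y)$ \emph{realizes} a graph $G$ if there are $(b_v)_{v\in G}$ such that $\{\varphi(x,b_v):v\in S\}$ is consistent for each clique $S$, and $\varphi(x,b_u)\wedge\varphi(x,b_v)$ is inconsistent for distinct non-adjacent $u,v$. A theory has $\PM$ if some formula realizes every finite graph. Otherwise it is $\NPM$.
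\end{definition}

Realizing complete multipartite graphs gives $\TP_2$. Realizing the incomparability graph of a binary tree gives $\mathrm{ATP}$ and $\mathrm{DCTP}_2$. Realizing interval graphs gives $\SOP_3$ \cite{KRS,Bai26}. This accounts for the inclusions stated in the introduction.

\begin{definition}[\cite{Mu23}]
Let $p$ be a partial type over a model $M$. Let $\mathcal M_p$ be the structure with domain $p(\MM)$ and a relation for the trace of each $L(M)$-formula. For a property $\mathcal P$ of theories, $p$ is \emph{internally $\mathcal P$} if $\mathrm{Th}(\mathcal M_p)$ has $\mathcal P$. A tuple is \emph{in $p$} if it is a concatenation of realizations of $p$. The type $p$ is \emph{co-$\NSOP_1$} if no $L(M)$-formula has $\SOP_1$ with parameters in $p$.
\end{definition}

\medskip\noindent\textbf{Independence relations}\medskip

Let $M$ be a model. A formula $\varphi(x,b)$ \emph{Kim-divides} over $M$ if its instances are inconsistent along some $M$-invariant Morley sequence starting with $b$. It \emph{Conant-divides} over $M$ if they are inconsistent along every such sequence. A formula \emph{Kim-forks} (\emph{Conant-forks}) if it implies a finite disjunction of Kim-dividing (Conant-dividing) formulas. We write $a\ind^K_Mb$ (respectively $a\ind^{K^*}_Mb$) if $\tp(a/Mb)$ contains no such formula.

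\begin{fact}[\cite{KR}]\label{kim}
In an $\NSOP_1$ theory the following hold for possibly infinite tuples.
\begin{enumerate}
\item The relation $\ind^K$ is symmetric and has finite character. If $\tp(a/Mb)$ has a global $M$-invariant extension, then $a\ind^K_Mb$.
\item If some $M$-invariant Morley sequence starting with $b$ is indiscernible over $Ma$, then $a\ind^K_Mb$.
\item \emph{(Independence theorem.)} If $a\equiv_Ma'$, $a\ind^K_Mb$, $a'\ind^K_Mc$ and $b\ind^K_Mc$, then some $a''\ind^K_Mbc$ realizes $\tp(a/Mb)\cup\tp(a'/Mc)$.
\end{enumerate}
\end{fact}

Applying (2) to consecutive blocks, we see that if $I$ is an $M$-invariant Morley sequence of length $\omega$ that is indiscernible over $Ma$, then $a\ind^K_MI$.

We will extract indiscernible and mutually indiscernible sequences by Ramsey's theorem and compactness, as in \cite[Lemma 1.2]{Che14}.

\section{Reflection for internally $\NSOP_1$ types}

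As in \cite{Mu23}, we use the characteristic sequence of Malliaris \cite{Mal},
\[R_n(y_1,\dots,y_n):=\exists x\bigwedge_{i\leq n}\varphi(x,y_i).\]
Inside $\mathcal M_p$ this is just a sequence of definable hypergraphs. Mutchnik builds two particular configurations in it using the independence theorem. We will build all graphs, by deleting one edge at a time.

\begin{proposition}\label{hyper}
Let $T'$ be $\NSOP_1$, and let $R_n(y_1,\dots,y_n)$, for $n\geq1$, be symmetric formulas. Suppose $(b_\eta)_{\eta\in2^{<\omega}}$ satisfies $R_n$ on every chain of $n$ nodes, and $\neg R_2(b_{\eta^\frown1},b_\nu)$ whenever $\nu\unrhd\eta^\frown0$. Then for every finite graph $G$ there are $(b_v)_{v\in G}$ such that
\begin{itemize}
\item[$(*_G)$] $R_{|S|}((b_v)_{v\in S})$ holds for each nonempty clique $S$, and $\neg R_2(b_u,b_v)$ holds for distinct non-adjacent $u,v$.
\end{itemize}
\end{proposition}

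\begin{proof}
The first claim is the argument of \cite[Proposition 3.14]{KR}, in the form used in \cite{Mu23}.

\begin{claim}
There are a model $N$ and global $N$-invariant types $q_0,q_1$ with $q_0|_N=q_1|_N$, such that Morley sequences in $q_0$ over $N$ satisfy every $R_n$, and Morley sequences in $q_1$ over $N$ satisfy $\neg R_2$.
\end{claim}

\begin{proof}
Skolemize, and by compactness index the tree by $2^{<\kappa}$, where $\kappa=(2^{|T'|})^+$. Let $\lambda_0$ be the root. Given $\lambda_i$ and $(d_j,e_j)_{j<i}$, choose $\alpha<\beta<\kappa$ such that
\[e_i:=b_{\lambda_i{}^\frown0^\alpha{}^\frown1}\quad\text{and}\quad d_i:=b_{\lambda_i{}^\frown0^\beta{}^\frown1}\]
have the same type over $d_{<i}e_{<i}$ in the Skolemized language. Put $\lambda_{i+1}=\lambda_i{}^\frown0^\beta{}^\frown1$. The $d_i$ lie on a branch, and $\neg R_2(e_i,e_j)$ holds for $i<j$.

Let $N$ be the Skolem hull of all the $d_i$ and $e_i$. Let $q_0$ and $q_1$ be the limit types of $(d_i)$ and $(e_i)$ along one nonprincipal ultrafilter. They are finitely satisfiable in $N$, agree on $N$, and have the required Morley sequences.
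\end{proof}

Call a Morley sequence in $q_0$ over $N$ of length $\omega$ a \emph{block}. All blocks have the same type over $N$.

\begin{claim}\label{twoblocks}
For each block $I$ there is a block $J\ind^K_NI$ such that $\neg R_2(b,b')$ for all $b\in I$ and $b'\in J$.
\end{claim}

\begin{proof}
We choose $b_k\models q_0|_{Nb_{<k}}\cup q_1|_{NI}$ inductively, keeping $I\ind^K_Nb_{\leq k}$. Take $b\models q_0|_{Nb_{<k}}$. Since $q_0|_N=q_1|_N$, there is $I'\equiv_NI$ with $b\models q_1|_{NI'}$. We have $I\ind^K_Nb_{<k}$, $I'\ind^K_Nb$ and $b_{<k}\ind^K_Nb$. So some $I''\ind^K_Nb_{<k}b$ realizes $\tp(I/Nb_{<k})\cup\tp(I'/Nb)$. Let $b_k$ be the image of $b$ under an automorphism over $Nb_{<k}$ taking $I''$ to $I$.

Put $J=(b_k)_{k<\omega}$. Any element of $I$ followed by $b_k$ begins a Morley sequence in $q_1$, so $J$ is as required.
\end{proof}

We now show, by induction on the number of non-edges of $G$, that there are blocks $(I_v)_{v\in G}$, mutually indiscernible over $N$, such that every choice of $b_v\in I_v$ satisfies $(*_G)$. If $G$ is complete, cut a long Morley sequence in $q_0$ into consecutive blocks.

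Otherwise, let $uv$ be a non-edge, and take blocks $(I_w)$ for the graph obtained by adding the edge $uv$. Let $C$ enumerate the blocks other than $I_u$ and $I_v$. By mutual indiscernibility, $C\ind^K_NI_u$ and $C\ind^K_NI_v$. Let $J$ be given by Claim \ref{twoblocks} for $I_u$. By symmetry and the independence theorem, there is
\[I'_v\models\tp(I_v/NC)\cup\tp(J/NI_u).\]
Replace $I_v$ by $I_v'$. The requirement for the non-edge $uv$ now holds. Every other requirement in $(*_G)$ omits $u$ or omits $v$, so it is preserved. Finally, extract mutually indiscernible sequences over $N$. They are again blocks, and every choice from them satisfies $(*_G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Proposition \ref{hyper} to $T'=\mathrm{Th}(\mathcal M_p)$ and the characteristic sequence of $\varphi$. For each finite $G$, the conclusion is a sentence of $T'$, so it holds in $\mathcal M_p$. It says that $\varphi$ realizes $G$ with parameters in $p$.
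\end{proof}

\begin{example}\label{sharp}
Take the generic triangle-free tripartite graph, with parts $P_1,P_2,P_3$, and let $p=\{P_1(y)\vee P_2(y)\}$. By \cite[Section 3]{Mu23}, $p$ is internally simple, and $xEy_1\wedge xEy_2$ has $\SOP_1$ with parameters in $p$. A finite set of instances with parameters in $p$ is consistent exactly when there is no edge among its parameters. So consistency is determined by pairs of instances, and the graph patterns supplied by Theorem \ref{main1} are the only ones that occur.
\end{example}

\section{Theories with symmetric Conant-independence}

Throughout this section, $\ind^{K^*}$ is symmetric over models. We begin with a finite version of a lemma from \cite[Section 5]{Mu23}.

\begin{lemma}\label{copy}
Let $c_1,\dots,c_n$ be finite tuples with each $\tp(c_i/Mc_{<i})$ finitely satisfiable in $M$. Distribute them in any way between two tuples $U$ and $V$. Then there is $V'\equiv_{MU}V$ such that $\tp(V'/MV)$ has a global $M$-invariant extension.
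\end{lemma}

\begin{proof}
Suppose $a\ind^{K^*}_Mb$ and $\tp(c/Mab)$ is finitely satisfiable in $M$. We claim that $ac\ind^{K^*}_Mb$. Otherwise some $\theta(x,z,b)\in\tp(ac/Mb)$ Conant-forks. Choose $m\in M$ with $\models\theta(a,m,b)$. Substituting $m$ for $z$ preserves Conant-dividing, so $\theta(x,m,b)$ Conant-forks, a contradiction.

A formula with a solution in $M$ does not Conant-fork over $M$. Starting from this, and using symmetry to add each $c_i$ to the appropriate side, we get $U\ind^{K^*}_MV$.

No $\theta(x,V)\in\tp(U/MV)$ Conant-divides. So for each such formula, some global $M$-invariant extension of $\tp(V/M)$ contains $\exists x(\theta(x,V)\wedge\theta(x,y))$. The space of $M$-invariant types is compact, so a single type $r(y)$ works for all $\theta$. Realize $r|_{MV}$, and apply compactness and an automorphism over $MV$ to obtain $V'$.
\end{proof}

Mutchnik showed that symmetry implies $\NSOP_4$ \cite[Theorem 6.2]{GFA}. That is the case of the directed $4$-cycle in the next theorem, and our use of invariance is modelled on his.

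\begin{theorem}\label{digraph}
Let $R(x,y)$ have an infinite chain. Let $H$ be a finite oriented graph whose underlying undirected graph has no triangles. Then there are $(c_v)_{v\in H}$ with $R(c_u,c_v)$ for every edge $u\to v$.
\end{theorem}

\begin{proof}
Call $W\subseteq H$ \emph{good} if there are tuples $(c_{v,s})_{v\in H,s\in\mathbb Z}$ such that
\begin{enumerate}
\item $R(c_{u,s},c_{v,t})$ holds whenever $u\to v$ and $s<t$;
\item for $v\in W$, the tuple $c_{v,s}$ does not depend on $s$.
\end{enumerate}
The chain shows that $\emptyset$ is good. It suffices to show that if $W$ is good and $v\notin W$, then $W\cup\{v\}$ is good. By compactness, we need only find new tuples for $1\leq s\leq k$, with $k$ arbitrary.

Write $c_s=(c_{w,s})_{w\in H}$. We may assume that $(c_s)$ is indiscernible over a model $M$ containing the constant tuples, and that each $\tp(c_s/Mc_{>s})$ is finitely satisfiable in $M$. To arrange this, Skolemize, extract an indiscernible sequence of order type $\omega+\mathbb Z$, and let $M$ be the hull of its first $\omega$ terms.

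Let $N^-$ and $N^+$ be the sets of in-neighbours and out-neighbours of $v$ outside $W$. There are no edges inside $N^-\cup N^+$. Apply Lemma \ref{copy}, listing indices in decreasing order, to
\[U=(c_0,c_2,\dots,c_{2k}),\qquad V=(c_{-k},\dots,c_{-1},\,c_3,c_5,\dots,c_{2k+1}).\]
Denote the entries of the resulting $V'$ by primes. For $w\neq v$ and $1\leq s\leq k$, put
\[\hat c_{w,s}=\begin{cases}c_{w,2s+1}&\text{if }w\in N^-,\\ c'_{w,2s+1}&\text{if }w\in N^+,\\ c_{w,2s}&\text{otherwise.}\end{cases}\]
Since $V'\equiv_{MU}V$ and no edge lies inside $N^-\cup N^+$, condition (1) holds for all edges not involving $v$.

It remains to choose one tuple for $v$. The tuple $c_{v,0}$ has the required relations to the constant tuples, and to $\hat c_{w,s}$ for $w\in N^+$. It also satisfies $R(c_{w,s},c_{v,0})$ for $w\in N^-$ and $-k\leq s\leq-1$. Now $(c_{-k},\dots,c_{-1})$ and $(c_3,\dots,c_{2k+1})$ are subtuples of $V$ with the same type over $M$. By invariance, they have the same type over $MV'$. Take an automorphism over $MV'$ sending the first to the second. The image of $c_{v,0}$ can serve as $\hat c_{v,s}$ for every $s$.
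\end{proof}

The final step uses the interval formula of \cite{KRS}, as in the conditional results of \cite{Mu26,Bai26}.

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose $T$ has $\SOP_1$. By Fact \ref{collapse}, some $R$ has $\SOP_3$. Given a finite graph $G$, let $H$ have vertices $a_i,b_i$ for $i\in G$, and $x_S$ for each clique $S$. Its edges are
\[a_i\to x_S\to b_i\quad(i\in S),\qquad b_i\to a_j\quad(i\neq j\text{ non-adjacent}).\]
A triangle would consist of some $x_S,b_i,a_j$ with $i,j\in S$ distinct and non-adjacent, so there is none. Realize $H$ by Theorem \ref{digraph}, keeping the same names.

The formulas $R(a_i,x)\wedge R(x,b_i)$ for $i\in S$ are satisfied by $x_S$. A common solution for non-adjacent $i\neq j$ would give the $3$-cycle $a_j\to x\to b_i\to a_j$. Thus $R(y,x)\wedge R(x,z)$ realizes $G$, and $T$ has $\PM$.

If $T$ is $\NTP_2$, it is therefore $\NSOP_1$, and hence simple.
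\end{proof}

\section{A non-simple $\NTP_2$ theory without the strict order property}

We start from a probability distribution on the linear orders of a set, as in the randomizations of \cite{BYK}. The distribution is not part of the language. The language only records arbitrary roundings of its finite marginals, at finer and finer precision. The distribution will give $\SOP_n$ and $\NTP_2$, and the freedom in rounding will give $\NSOP$.

The difficulty is that an existential quantifier can detect an exact threshold in the distribution, and so undo the rounding. To prevent this, we allow each element finitely many small extra errors at each scale, recorded by \emph{marks}. The existence of a witness will then be decided by a finer rounding, and the theory will eliminate quantifiers.

\medskip\noindent\textbf{Random orders}\medskip

A \emph{random order} $\mu$ on a set $A$ assigns to each finite $F\subseteq A$ a probability distribution $\mu|F$ on the linear orders of $F$, compatibly with restriction. The random orders on $A$ form a compact convex set. Let $d$ denote total variation distance. It is at most $1$, it is convex in each argument, and it does not increase under restriction.

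\begin{lemma}\label{glue}
\emph{(1)} Random orders on $A_1$ and $A_2$ that agree on the finite set $A_1\cap A_2$ have a common extension to $A_1\cup A_2$.

\emph{(2)} Let $\nu,\nu'$ be random orders on a finite set $Y$, and let $\tilde\nu$ extend $\nu$ to $Y\cup\{x\}$. Then $\nu'$ has an extension $\tilde\nu'$ to $Y\cup\{x\}$ with $d(\tilde\nu,\tilde\nu')\leq d(\nu,\nu')$.
\end{lemma}

\begin{proof}
For (1), by compactness we may take both sets finite. Sample the two orders independently given their common restriction, and amalgamate them. For (2), insert $x$ using the conditional probabilities of $\tilde\nu$, and arbitrarily where these are undefined.
\end{proof}

\medskip\noindent\textbf{The class $\cK$}\medskip

Put $t_1=1$, and for $n\geq1$ put
\[r_n=n2^n,\qquad\delta_{n,s}=(t_n/4)^s,\qquad\eta_n=\tfrac14\delta_{n,r_n},\qquad t_{n+1}=\tfrac12\eta_n.\]
Then $\eta_n$ decreases to $0$, and
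\begin{equation}\label{constants}
\sum_{j>n}t_j\leq\eta_n,\qquad 4\eta_n\leq\delta_{n,s}\leq t_n/4\quad\text{for }1\leq s\leq r_n.
\end{equation}
Call a random order on a set of size at most $m+1$ an \emph{$m$-colour} if its probabilities are multiples of $1/N_m$. Here the integer $N_m$ is chosen so large that every random order on such a set is within $\eta_m/2$ of an $m$-colour.

A \emph{cell of level $m\geq1$} in a set $A$ is a pair $(m,F)$ with $F\subseteq A$ and $|F|\leq m+1$. We say that the cell \emph{contains} the elements of $F$. Our structures carry the following data, in a countable language.
\begin{itemize}
\item Each cell $(m,F)$ has an $m$-colour $c(m,F)$ on $F$. For each $m$, this is coded by finitely many relation symbols.
\item For each $n\geq1$ there are unary functions $f_{n,1},\dots,f_{n,n}$. There are also unary predicates $P_{n,m,I}$ for $1\leq m<n$ and $I\subseteq\{1,\dots,n\}$ with $|I|\leq m$. The values of these symbols at $x$ form the \emph{$n$-th mark} of $x$. It determines the set of cells
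\[D_n(x)=\bigl\{(m,\{x\}\cup\{f_{n,i}(x):i\in I\}):P_{n,m,I}(x)\text{ holds}\bigr\}.\]
\end{itemize}
The mark is \emph{trivial} if every $f_{n,i}(x)=x$ and every $P_{n,m,I}(x)$ fails. Write $y\prec x$ if $y=f_{n,i}(x)\neq x$ for some $n,i$. Write $\langle a\rangle$ for the substructure generated by $a$. Since all functions are unary, a union of substructures is a substructure.

For a set $S$ of cells containing $x$, let $Y_S$ be the set of other elements contained in them. An \emph{$n$-system at $x$} is a nonempty such set $S$, with all levels less than $n$ and with $|Y_S|\leq n$. Then $|S|\leq r_n$. Every nonempty subset of $D_n(x)$ is an $n$-system at $x$.

Let $S$ be an $n$-system at $x$. For $C=(m,F)\in S$ and a random order $\tilde\nu$ on a set containing $F$, define the \emph{excess}
\[e_n(x,C,\tilde\nu)=d(\tilde\nu|F,c(C))-\eta_m-\sum\{t_j:j<n,\ C\in D_j(x)\}.\]
This is convex in $\tilde\nu$ and at most $1$. For a random order $\nu$ on $Y_S$, put
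\[\rho_n(x,S,\nu)=\min_{\tilde\nu}\ \max_{C\in S}\ e_n(x,C,\tilde\nu),\]
where $\tilde\nu$ ranges over the extensions of $\nu$ to $Y_S\cup\{x\}$. By Lemma \ref{glue}(2), $\rho_n$ is $1$-Lipschitz in $\nu$. Say that $S$ is \emph{$n$-certified at $x$} if
\[\rho_n\bigl(x,S,c(n,Y_S)\bigr)\leq t_n-\delta_{n,|S|}.\]
This depends only on the colours of the cells in $S$, on which of these cells belong to $D_j(x)$ for each $j<n$, and on $c(n,Y_S)$.

\begin{definition}
Let $\cK$ be the class of structures satisfying the following.
\begin{itemize}
\item[(K1)] The relation $\prec$ has no cycles.
\item[(K2)] There is a random order $\mu$, called a \emph{witness}, such that for every cell,
\[d(\mu|F,c(m,F))\leq\eta_m+\sum\{t_j:(m,F)\in D_j(z)\text{ for some }z\in F\}.\]
\item[(K3)] For all $x$ and $n$, every nonempty subset of $D_n(x)$ is $n$-certified at $x$.
\end{itemize}
\end{definition}

Conditions (K1) and (K3) are sets of universal sentences. The class $\cK$ is closed under substructures and, by compactness of the space of random orders, under unions of chains.

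Only indices $j>m$ occur in the sum in (K2). So by \eqref{constants}, any witness satisfies
\begin{equation}\label{error}
d(\mu|F,c(m,F))\leq2\eta_m.
\end{equation}
Consequently, for every $n$-system $S$ at $x$,
\begin{equation}\label{lipschitz}
\bigl|\rho_n(x,S,\mu|Y_S)-\rho_n(x,S,c(n,Y_S))\bigr|\leq2\eta_n.
\end{equation}

\medskip\noindent\textbf{Quantifier elimination}\medskip

The key point is that (K3) spreads from marked systems to all systems.

\begin{lemma}\label{key}
Let $B\in\cK$, and let $S$ be an $n$-system at $x\in B$. Suppose $x\not\prec y$ for all $y\in Y_S$. Then $S$ is $n$-certified at $x$.
\end{lemma}

\begin{proof}
Fix a witness $\mu$. Write $t=t_n$, $\eta=\eta_n$, $\delta_i=\delta_{n,i}$, $s=|S|$ and $S_0=S\cap D_n(x)$. If $S_0=S$, we are done by (K3). So assume $S_0\neq S$. By \eqref{lipschitz}, it suffices to show
\begin{equation}\label{goal}
\rho_n(x,S,\mu|Y_S)\leq t-\delta_s-2\eta.
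\end{equation}
We will use that $\delta_s+3\eta\leq2\delta_s\leq t/2$, by \eqref{constants}.

By hypothesis, no cell of $S$ belongs to $D_j(y)$ for any $j$ and any $y\in Y_S$. So (K2) and \eqref{constants} give
\[e_n(x,C,\mu)\leq t+\eta\quad(C\in S_0),\qquad e_n(x,C,\mu)\leq\eta\quad(C\in S\setminus S_0).\]
If $S_0=\emptyset$, this proves \eqref{goal}.

Otherwise $S_0$ is certified by (K3), and $1\leq|S_0|\leq s-1$. By \eqref{lipschitz}, some extension of $\mu|Y_{S_0}$ to $Y_{S_0}\cup\{x\}$ has excess at most $t-\delta_{s-1}+2\eta$ on every cell of $S_0$. Glue it to $\mu|Y_S$ by Lemma \ref{glue}(1), obtaining $\nu$ on $Y_S\cup\{x\}$. On this set, form the mixture
\[\nu'=(1-t/2)\,\mu+(t/2)\,\nu.\]
It extends $\mu|Y_S$. For $C\in S_0$, convexity and the identity $(t/2)\delta_{s-1}=2\delta_s$ give
\begin{align*}
e_n(x,C,\nu')&\leq(1-t/2)(t+\eta)+(t/2)(t-\delta_{s-1}+2\eta)\\
&\leq t-2\delta_s+2\eta\leq t-\delta_s-2\eta.
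\end{align*}
For $C\in S\setminus S_0$, we have $e_n(x,C,\nu')\leq\eta+t/2\leq t-\delta_s-2\eta$. This proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{extend}
Let $B,B'\in\cK$, let $Y\subseteq B$ be finite, and let $x\in B\setminus Y$ satisfy $x\not\prec y$ for all $y\in Y$. Let $n\geq\max(2,|Y|)$, and let $g\colon Y\to B'$ be an injection preserving colours of levels at most $n$. Then $B'$ has a one-point extension $B'\cup\{x'\}\in\cK$ such that, on setting $g(x)=x'$:
\begin{enumerate}
\item $g$ preserves colours of levels less than $n$;
\item $g$ preserves the $j$-th mark of $x$ whenever $j<n$ and all $f_{j,i}(x)$ lie in $Y\cup\{x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of all cells $(m,F)$ with $m<n$ and $x\in F\subseteq Y\cup\{x\}$. Transport their colours to $g\Lambda$. Define the marks of $x'$ as follows.
\begin{itemize}
\item For $j<n$, put $f_{j,i}(x')=g(f_{j,i}(x))$ if $f_{j,i}(x)\in Y\cup\{x\}$, and $f_{j,i}(x')=x'$ otherwise. Let $P_{j,m,I}(x')$ hold exactly when $P_{j,m,I}(x)$ holds and $f_{j,i}(x)\in Y\cup\{x\}$ for all $i\in I$. Then $D_j(x')=g(D_j(x)\cap\Lambda)$.
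\item Let the $f_{n,i}(x')$ list $gY$, padded with $x'$, and let every $P_{n,m,I}(x')$ hold. Then $D_n(x')=g\Lambda$.
\item For $j>n$, let the $j$-th mark of $x'$ be trivial.
\end{itemize}
Thus (1) and (2) hold.

For $j\leq n$, a $j$-system $S\subseteq\Lambda$ is $j$-certified at $x$ exactly when $gS$ is $j$-certified at $x'$, since $g$ preserves all the data involved. So (K3) holds at $x'$: for $j<n$ by (K3) in $B$, and for $j=n$ by Lemma \ref{key}.

Let $\mu'$ be a witness for $B'$. Since $g\Lambda$ is certified, \eqref{error} in $B'$ and the Lipschitz property give
\[\rho_n(x',g\Lambda,\mu'|gY)\leq t_n-\delta_{n,|\Lambda|}+2\eta_n\leq t_n.\]
Take an extension of $\mu'|gY$ attaining this minimum, and glue it to $\mu'$ to get a random order $\mu''$ on $B'\cup\{x'\}$. Every cell of $g\Lambda$ lies in $D_n(x')$, so $\mu''$ satisfies (K2) on these cells. Give each remaining new cell $(m,F)$ a colour within $\eta_m$ of $\mu''|F$.

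No mark of an old element involves $x'$. So (K1) holds, and the old instances of (K2) and (K3) are unchanged.
\end{proof}

The ordered set $(\omega,<)$ gives a member of $\cK$, with trivial marks and with each colour concentrated on the given order. Extend it to an existentially closed member $M$ of $\cK$, and let
\[T^*=\mathrm{Th}(M).\]

Expand $M$ by a sort for the real field and by functions giving the probabilities of a witness. Let $\MM^+$ be a monster model of this expansion, and let $\MM\models T^*$ be its reduct. Standard parts of the probabilities define a random order $\mu$ on $\MM$, invariant under $\mathrm{Aut}(\MM^+)$. It is a witness. Indeed, for each $J$, the inequality in (K2) with the sum cut off at $J$ and with $\eta_J$ added is first-order and holds in $M$. Hence $\MM\in\cK$.

\begin{proposition}\label{qe}
Let $A$ be a countable substructure of $\MM$, and let $B\in\cK$ be a countable extension of $A$. Then $B$ embeds into $\MM$ over $A$. Consequently, $T^*$ eliminates quantifiers.
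\end{proposition}

\begin{proof}
Since $M$ is existentially closed, when $B'=M$ in Lemma \ref{extend} we can find an element $x'\in M\setminus gY$ satisfying (1) and (2). For fixed $B,Y,x,n$, the assertion that this can be done for every $g$ is a first-order sentence. So it also holds in $\MM$.

By saturation, it suffices to prove the following for all finite $Y_0\subseteq A$ and $X\subseteq B\setminus A$, and all $\ell$. There is an injection $g\colon Y_0\cup X\to\MM$ that fixes $Y_0$, preserves colours of levels at most $\ell$, and preserves the $j$-th mark of $z\in X$ whenever $j\leq\ell$ and all $f_{j,i}(z)$ lie in $Y_0\cup X$.

We use induction on $|X|$, for all $\ell$ at once. The case $X=\emptyset$ is clear. Otherwise, by (K1), choose $x\in X$ with $x\not\prec z$ for all $z\in X$. Put $Y=Y_0\cup(X\setminus\{x\})$. As $A$ is a substructure, $x\not\prec y$ for all $y\in Y$. Choose $n>\max(1,\ell,|Y|)$. Apply the induction hypothesis to $X\setminus\{x\}$, with $n$ in place of $\ell$. Then extend the resulting map to $x$ by the first paragraph. The marks of the elements of $Y$ do not involve $x$, so this completes the induction.

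It follows that isomorphisms between finitely generated substructures of $\MM$ form a back-and-forth system. This gives quantifier elimination.
\end{proof}

\medskip\noindent\textbf{Classification of $T^*$}\medskip

Let $A_1,A_2$ be countable substructures of $\MM$. Call a cell in $A_1\cup A_2$ \emph{crossing} if it lies in neither $A_1$ nor $A_2$. A crossing cell belongs to no $D_j(z)$. So by (K2), its colour is within $\eta_m$ of the corresponding marginal of $\mu$, where $m$ is its level.

\begin{lemma}\label{recolour}
Let $\nu$ be a random order on $A_1\cup A_2$ agreeing with $\mu$ on $A_1$ and on $A_2$. Give each crossing cell $(m,F)$ any $m$-colour within $\eta_m$ of $\nu|F$, and change nothing else. The resulting structure embeds into $\MM$ over $A_2$.
\end{lemma}

\begin{proof}
Conditions (K1) and (K3) do not involve crossing cells, and $\nu$ is a witness. Apply Proposition \ref{qe}.
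\end{proof}

We use the following notation. For an indiscernible sequence $(b_s)$, write $B_s=\langle b_s\rangle$. Its \emph{kernel} $Z$ is the substructure of those elements $v(b_s)$, with $v$ a term, whose value does not depend on $s$. By indiscernibility, $B_s\cap B_{s'}=Z$ for $s\neq s'$.

The next proof combines two known ideas: randomization preserves $\mathrm{NIP}$ \cite{BY}, and generic predicates preserve $\NTP_2$ under suitable hypotheses \cite{Che14}. We give a direct argument.

\begin{proposition}\label{ntp2}
$T^*$ is $\NTP_2$.
\end{proposition}

\begin{proof}
Suppose $\varphi(x,y)$ has $\TP_2$. Then there are rows $(b_{j,s})_{s<\omega}$, for $j<\omega_1$, that are mutually indiscernible in $\MM^+$, such that $\varphi$ is inconsistent along each row and some $a$ satisfies $\varphi(a,b_{j,0})$ for all $j$.

\begin{claim}
There is $j$ such that, for all finite tuples of terms $u(x)$ and $v(y)$, the $\mu$-distribution of the order type of $(u(a),v(b_{j,s}))$, including its equalities, does not depend on $s$.
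\end{claim}

\begin{proof}
Suppose not. The language is countable, so we can fix $u,v$, an order type $\theta$ and $\varepsilon>0$ that witness the failure for infinitely many rows. Write $\pi(a,b)$ for the probability that $(u(a),v(b))$ has order type $\theta$. On each of these rows, $\pi(a,\cdot)$ takes two values $\alpha_j,\beta_j$ with $\beta_j-\alpha_j>\varepsilon$.

Take $J$ such rows, renumbered $1,\dots,J$. By mutual indiscernibility, for each $\sigma\in\{\pm1\}^J$ there is $a_\sigma$ such that $\pi(a_\sigma,b_{j,0})$ is $\beta_j$ when $\sigma_j=1$ and $\alpha_j$ when $\sigma_j=-1$. Averaging uniformly over $\sigma$, we get
\begin{equation}\label{average}
\mathbb E_\sigma\sum_{j\leq J}\sigma_j\,\pi(a_\sigma,b_{j,0})>\varepsilon J/2.
\end{equation}

Now fix a linear order on the finitely many entries of the $u(a_\sigma)$ and $v(b_{j,0})$. Let $w_\sigma\in\{0,1\}^J$ record those $j$ for which $(u(a_\sigma),v(b_{j,0}))$ has order type $\theta$. This vector is determined by the order type of $u(a_\sigma)$ and the positions of its entries among at most $J|v|$ fixed points. So the set $W$ of vectors $w_\sigma$ has size $O(J^{|u|})$, uniformly in the order. Massart's inequality \cite{Mas} states that for finite nonempty $W\subseteq\{0,1\}^J$,
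\[\mathbb E_\sigma\max_{w\in W}\sum_j\sigma_jw_j\leq\sqrt{2J\log|W|}.\]
Averaging over the order with respect to $\mu$, the left side of \eqref{average} is $O(\sqrt{J\log J})$. This is a contradiction for large $J$.
\end{proof}

Let $(b_s)$ be the row given by the claim, with kernel $Z$. Put $A_1=\langle a\rangle\cup Z$ and $A_2=\bigcup_sB_s$. The equalities in the claim show that $A_1\cap A_2=Z$. So there is a bijection
\[g_s\colon A_1\cup B_0\to A_1\cup B_s\]
that fixes $A_1$ and sends $v(b_0)$ to $v(b_s)$ for each term $v$. It is an isomorphism on $A_1$ and on $B_0$, and by the claim it preserves $\mu$.

Recolour the crossing cells inside each $A_1\cup B_s$ by transporting colours along $g_s$. These instructions do not conflict, since two of the sets $A_1\cup B_s$ meet only in $A_1$. Each $g_s$ is now an isomorphism.

Apply Lemma \ref{recolour} with $\nu=\mu$. We obtain $a'$ such that every $(a',b_s)$ has the same quantifier-free type as $(a,b_0)$. By quantifier elimination, $\varphi(a',b_s)$ holds for all $s$. This contradicts the inconsistency of the row.
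\end{proof}

\begin{proposition}\label{nsop}
$T^*$ does not have the strict order property.
\end{proposition}

\begin{proof}
Suppose $\varphi(x,y)$ has $\SOP$. We may take $\varphi$ to be quantifier-free, mentioning only colours of levels at most $\ell$. Extract a sequence $(a_s,b_s)_{s\in\mathbb Z}$, indiscernible in $\MM^+$, such that the sets $\varphi(\MM,b_s)$ increase and $\varphi(a_s,b_{s'})$ holds exactly when $s<s'$. Put $a=a_0$. In $\MM^+$ we have
\[b_{-2}\equiv_ab_{-1},\qquad b_1\equiv_ab_2,\qquad b_{-2}b_{-1}\equiv b_1b_2.\]

Let $Z$ be the kernel of $(b_s)$, and put $A_1=\langle a\rangle\cup Z$ and $A_2=B_1\cup B_2$. The first two equivalences show that $A_1\cap B_s=Z$ for $s=\pm1,\pm2$. So there are bijections
\[h\colon A_1\cup B_{-2}\cup B_{-1}\to A_1\cup A_2,\qquad g\colon A_1\cup B_1\to A_1\cup B_2,\]
both fixing $A_1$, induced by $b_{-2}b_{-1}\mapsto b_1b_2$ and by $b_1\mapsto b_2$ respectively.

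On $A_1\cup A_2$, let $\mu^1=\mu$, and let $\mu^0$ be the transport of $\mu$ along $h$. For $\lambda\in[0,1]$, put
\[\mu^\lambda=(1-\lambda)\mu^0+\lambda\mu^1.\]
By the three equivalences, $\mu^0$ and $\mu^1$ agree with $\mu$ on $A_1$ and on $A_2$, and both are preserved by $g$. The same is therefore true of every $\mu^\lambda$.

A \emph{$\lambda$-colouring} assigns to each crossing cell $(m,F)$ inside $A_1\cup B_1$ an $m$-colour within $\eta_m$ of $\mu^\lambda|F$. It defines a structure on $A_1\cup B_1$, and hence a truth value for $\varphi(a,b_1)$.

\begin{claim}
All $\lambda$-colourings give the same truth value $\tau(\lambda)$.
\end{claim}

\begin{proof}
Suppose $\gamma$ makes $\varphi(a,b_1)$ true and $\gamma'$ makes it false. Use $\gamma$ on $A_1\cup B_1$, and use the transport of $\gamma'$ along $g$ on $A_1\cup B_2$. Give the remaining crossing cells $(m,F)$ colours within $\eta_m$ of $\mu^\lambda|F$. Lemma \ref{recolour} then yields an element of $\varphi(\MM,b_1)\setminus\varphi(\MM,b_2)$, which is impossible.
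\end{proof}

The function $\tau$ is locally constant. Indeed, given $\lambda$, choose a $\lambda$-colouring with all errors at most $\eta_m/2$. If $|\lambda'-\lambda|\leq\eta_\ell/2$, then its colours of levels at most $\ell$ are part of a $\lambda'$-colouring, so $\tau(\lambda')=\tau(\lambda)$. Hence $\tau$ is constant on $[0,1]$.

But the actual colours on $A_1\cup B_1$ form a $1$-colouring that makes $\varphi$ true. The colours transported by $h$ from $A_1\cup B_{-2}$ form a $0$-colouring that makes $\varphi$ false. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Propositions \ref{ntp2} and \ref{nsop}, it remains to show that $T^*$ has $\SOP_n$ for each $n\geq3$. Choose $m$ with $2n\eta_m<1$. Let $R(x,y)$ say that $x\neq y$ and that $c(m,\{x,y\})$ is concentrated on the order $x<y$. The copy of $\omega$ in $M$ is an infinite chain for $R$.

By \eqref{error}, $R(a,b)$ implies that $a<b$ has $\mu$-probability at least $1-2\eta_m$. An $n$-cycle for $R$ would therefore give positive probability to $a_1<\dots<a_n<a_1$, which is absurd.
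\end{proof}

Theorems \ref{main2} and \ref{main3} leave the following case open.

\begin{question}\label{open}
For a fixed $n\geq4$, is every $\NSOP_n$ theory that is $\NPM$ also $\NSOP_1$?
\end{question}

By Theorem \ref{main2}, the answer for $n=4$ is yes if Conant-independence is symmetric in all $\NSOP_4$ theories \cite[Problem 6.4]{GFA}.

\end{document}
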